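# Opening of Acute Angled Corners for One Phase Muskat Interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** An acute corner on a one phase Muskat interface is known to stay rigid for a short time. We determine how this rigidity ends. For general interfaces, corners and cusps keep their angle throughout their waiting time and open discontinuously at its last instant $T$. On a Lipschitz graph of any slope, a corner of angle $\theta<\pi/2$ jumps to the angle $\pi-\theta$, with the same bisector, and is analytic immediately afterwards. Near $T$ the interface is asymptotically self-similar on the scale $|t-T|^{\frac{\pi-\theta}{\pi-2\theta}+o(1)}$, with profiles that depend only on $\theta$. Thus the behavior that King, Lacey and Vázquez found in special solutions is universal for graphs. We prove corresponding results for edges and circular conical points in every dimension.

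## 1. Introduction

An incompressible fluid sinking through a porous medium obeys Darcy's law. With the physical constants set to one, its velocity $\mathbf v$ and pressure $\Pi$ satisfy

$$\mathbf v=-\nabla \Pi-e_n,\quad \nabla\cdot \mathbf v=0\ \text{ in }\mathcal O(t)\subset\mathbb R^n,\qquad \Pi=0\ \text{ on }\partial\mathcal O(t),\tag{1.1}$$

and the interface moves with the fluid. This is the one phase Muskat problem. In a frame falling at unit speed it becomes the Hele-Shaw problem with injection from infinite depth. Global solutions exist for periodic Lipschitz graphs [DGN], for bounded uniformly continuous graphs [STT], and for general domains whose boundary lies in a horizontal strip [AK]. They need not be smooth for $t>0$, because a sharp tip can stay fixed in the falling frame for a positive time, its *waiting time*.

The beginning of the waiting period is well understood. In the plane, obtuse corners smooth out at once and acute corners wait [KLV], [CJK]. Choi and Kim [CK] related waiting to the growth of the initial pressure, and Sakai [Sa] analyzed planar corners and cusps for small times. For (1.1), Agrawal, Patel and Wu [APW] built local solutions with acute corners and cusps. They proved that, on a short interval controlled by a weighted energy, the tip falls vertically and its two tangent directions do not change. Alazard and Koch [AK] proved waiting and immediate motion under cone conditions in all dimensions; see [Li] for point injection.

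Much less is known about the end of the waiting period. King, Lacey and Vázquez [KLV] constructed special self-similar solutions in which the angle is constant and then jumps to its supplement. To our knowledge, no result shows that a general solution does this, or even excludes a gradual widening of the angle. The energy of [APW] does not accommodate obtuse corners, so it cannot see such a jump. The recent description of Hele-Shaw singularities by Collins, Kim and Munoz [CKM] concerns collisions and closing holes away from the initial boundary.

In this paper we follow an acute corner until it disappears. We show that the angle is constant on the entire waiting interval and that it always jumps at the end. For Lipschitz graphs we identify the new angle, the length scale of the transition and its shape. No smallness or symmetry is assumed, and the two sides of the corner need only have tangents at the tip.

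The proof treats the waiting time as a threshold for the obstacle problem solved by the time integral of the pressure. At the tip, the zero blow-up limit is stable and every nonzero limit is unstable. A nonzero limit must therefore appear at time $T$, and it cannot appear earlier. In the cone it defines, the pressure vanishes more slowly than quadratically, and this produces the anomalous length scale. We borrow the obstacle formulation from [EJ], [Gu], [AK], the monotonicity formula from Weiss [We], the reflection method in small domains from [BN], and a scaling argument for decay rates in the style of [Si].

*Outline*: The rest of this section sets up the obstacle problem, and Section 2 states the results. Section 3 collects the basic estimates. Section 4 proves rigidity up to the waiting time and the existence of a jump. Section 5 identifies the new cone, and Section 6 establishes the self-similar asymptotics. The Appendix states the results we quote.

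### 1.1 Formulation

Write $x=(x',x_n)\in\mathbb R^n$ with $n\ge2$. Let $S=\partial B_1$ and $A_r=-re_n$. We use the rescaling $v^{(r)}(x)=r^{-2}v(rx)$. Solutions and comparison functions for the obstacle problem belong to $W^{2,q}_{loc}$ for all $q<\infty$, and hence to $C^1$.

An *$L$-subgraph* is a set $\{x_n<f(x')\}$ with $\operatorname{Lip}f\le L$. A nonempty open set other than $\mathbb R^n$ is an $L$-subgraph exactly when it is invariant under translations by

$$\Gamma=\{\xi:\ \xi_n<-L|\xi'|\}.$$

Given $L$, we call $v$ *monotone* if $v(x+\xi)\ge v(x)$ for all $\xi\in\Gamma$.

For an open Lipschitz cone $K$, let $\lambda(K)$ be the degree of the positive homogeneous harmonic function in $K$ that vanishes on $\partial K$. Then $\lambda(\lambda+n-2)$ is the first Dirichlet eigenvalue $\mu_1(K\cap S)$. In particular, $\lambda(K)>2$ if and only if $\mu_1(K\cap S)>2n$.

Pass to the falling frame by setting $\Omega_t=\mathcal O(t)+te_n$ and $p_t(x)=\Pi(x-te_n,t)$, extended by zero. A subscript $t$ never denotes a derivative. For classical solutions the sets $\Omega_t$ increase and $\partial_t\chi_{\Omega_t}=\Delta p_t$. Hence $u_t=\int_0^tp_s\,ds$ satisfies $\Delta u_t=\chi_{\Omega_t}-\chi_{\Omega_0}$.

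### 1.2 The system

Throughout, $\Omega_0$ is open and connected, and

$$\{x_n<h_-\}\subset\Omega_0\subset\{x_n<h_+\}$$

for some constants $h_\pm$. For $t>0$ we solve

$$\begin{gathered}u_t\ge0,\qquad \Delta u_t=\chi_{\{u_t>0\}\setminus\Omega_0}\ \text{ in }\mathbb R^n,\\ u_t=0\text{ for large }x_n,\qquad u_t-t\max(-x_n,0)\text{ bounded}.\end{gathered}\tag{1.2}$$

We define $\Omega_t=\{u_t>0\}$ and $u_0=0$. This is the weak formulation of (1.1) studied in [AK], where it is shown to extend the classical flow of smooth graphs. The properties we need are proved in Proposition 3.4.

The waiting time of $x_0\in\partial\Omega_0$ is

$$T=\sup\{t\ge0:\ u_t(x_0)=0\}.$$

Thus $x_0\in\partial\Omega_t$ for $t\le T$, and $x_0\in\Omega_t$ for $t>T$. In the original frame, the tip moves with velocity $-e_n$ during $[0,T]$.

## 2. Main Results

**Definition 2.1.** A set $\Omega$ has *tangent cone* $K$ at $x_0$ if $K$ is an open cone, possibly empty, and $\chi_{(\Omega-x_0)/r}\to\chi_K$ in $L^1_{loc}$ as $r\to0$.

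A point $x_0\in\partial\Omega_0$ is *acute* if there are $r_0>0$, a smooth domain $\Sigma\subset S$ with $\mu_1(\Sigma)>2n$, and a compact set $F\subset\Sigma$ such that $(\Omega_0-x_0)\cap B_{r_0}$ lies in the cone over $F$.

In the plane, $x_0$ is a *corner of angle $\theta$* if near $x_0$ the domain lies between two arcs whose tangents at $x_0$ enclose the interior angle $\theta$. The case $\theta=0$ is a cusp, with $K=\emptyset$. Corners with $0\le\theta<\pi/2$ are acute. For $L$-subgraphs, convergence in $L^1_{loc}$ is equivalent to locally uniform convergence of the graphs.

Our first theorem makes no graph assumption.

**Theorem 2.2.** *Let $x_0$ be an acute point at which $\Omega_0$ has a tangent cone $K$. Then $0<T\le (x_0)_n-h_-$, and the following hold.*

1. *For every $t<T$, the tangent cone of $\Omega_t$ at $x_0$ is $K$. Moreover, $\Omega_t\cap B_r(x_0)$ lies within distance $o(r)$ of $\Omega_0$.*
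2. *At time $T$ the tip has opened by a definite amount:*
$$\liminf_{r\to0}r^{-n}|(\Omega_T\setminus\Omega_0)\cap B_r(x_0)|>0.$$
3. *If $n=2$ and $x_0$ is a corner of angle $\theta\in[0,\pi/2)$, then the angle*
$$\Theta=\lim_{r\to0}2r^{-2}|\Omega_T\cap B_r(x_0)|$$
*exists and belongs to $\{\pi-\theta,\ \pi+\theta,\ 2\pi-\theta\}$.*

For graphs we can say exactly what happens. Let $2\le d\le n$, let $\mathbb R^n=\mathbb R^d\times\mathbb R^{n-d}$ be any orthogonal splitting, and let $\nu\in\mathbb R^d$ be a unit vector. The *round cone* of half-aperture $a$ is

$$K(a)=\{(y,z):\ y\cdot\nu>|y|\cos a\}.$$

This includes all planar corners ($d=n=2$), edges ($d=2<n$) and circular cones ($d=n$).

Put $a_d=\arctan\sqrt{d-1}$. The harmonic polynomial

$$Y=d(y\cdot\nu)^2-|y|^2$$

is positive in $K(a_d)$ and vanishes on its boundary, so $\lambda(K(a_d))=2$. The function $\cos a\,\sin^{d-1}a$ increases on $(0,a_d)$ and decreases on $(a_d,\pi/2)$. Hence each $a\in(0,a_d)$ has a unique *conjugate* $a^*\in(a_d,\pi/2)$ with

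$$\cos a^*\sin^{d-1}a^*=\cos a\,\sin^{d-1}a.\tag{2.1}$$

For $d=2$ this says $2a^*=\pi-2a$. For $d=3$ it says $\cos^2a+\cos a\cos a^*+\cos^2a^*=1$.

**Theorem 2.3.** *Let $\Omega_0=\{x_n<f_0(x')\}$ with $f_0$ bounded and Lipschitz. Suppose that its tangent cone at $x_0\in\partial\Omega_0$ is $K=K(a)$ with $0<a<a_d$. Then $0<T<\infty$, each $\Omega_t$ is a Lipschitz subgraph $\{x_n<f_t(x')\}$, and:*

1. *for $t<T$, the tangent cone of $\Omega_t$ at $x_0$ is $K(a)$;*
2. *for $t=T$, the tangent cone is $K^*=K(a^*)$, with the same axis;*
3. *for $t>T$, the function $f_t$ is real analytic near $x_0'$.*

*In particular, a planar corner or an edge of angle $\theta<\pi/2$ jumps to the angle $\pi-\theta$.*

The last theorem resolves the jump in space and time.

**Theorem 2.4.** *In the setting of Theorem 2.3, let $\lambda=\lambda(K^*)\in(1,2)$. There are domains $D_-$ and $D_+$, depending only on $K$, and a length*

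$$\ell(t)=|t-T|^{\frac1{2-\lambda}+o(1)}$$

*with the following properties.*

1. *As $t\to T^\pm$, the graphs bounding $(\Omega_t-x_0)/\ell(t)$ converge locally uniformly to the graph bounding $D_\pm$. Both domains are asymptotic to $K^*$ at infinity. The tangent cone of $D_-$ at the origin is $K$. The domain $D_+$ contains $\overline K$ and has analytic boundary.*
2. *Write $K=\{x_n<k(x')\}$. If $f_0(x_0'+x')-f_0(x_0')-k(x')=O(|x'|^{1+\sigma})$ for some $\sigma>0$, then $\ell(t)\sim c|t-T|^{1/(2-\lambda)}$ with $c>0$.*
3. *Let $n=2$, $\theta=2a$ and $\gamma=\theta/\pi$, so that $\frac1{2-\lambda}=\frac{\pi-\theta}{\pi-2\theta}$. Take $\nu$ as the positive real direction. Then $D_\pm$ is a dilate of the image of $\{\operatorname{Re}\zeta>0\}$ under*
$$Z_-(\zeta)=\zeta^\gamma+\zeta^{1-\gamma},\qquad Z_+(\zeta)=\int_1^\zeta \mathsf P_{-\gamma}(s)\,ds,$$
*where $\mathsf P_{-\gamma}$ is the Legendre function.*

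In particular, the interface above the tip rises in the falling frame by $(c+o(1))\ell(t)$ just after time $T$, with $c>0$. Self-similar wedge flows go back to [KLV], and we claim no novelty for the two formulas in part 3. The new assertion is that every solution converges to them.

Some cases remain open. For cones that are not round, Theorem 2.2 gives the jump but does not identify the new cone. Theorems 2.3 and 2.4 do not cover cusps or non-graph interfaces, and we do not decide which of the values in Theorem 2.2(3) occur for such interfaces.

## 3. A priori estimates

### 3.1 Comparison and compactness

We use the Phragmén–Lindelöf principle without further comment. In a subdomain of a half-space, a subharmonic function that is bounded above and nonpositive on the boundary is nonpositive.

**Lemma 3.1.** *Let $u,v\ge0$. If $\Delta u\ge\chi_{A^c}$ a.e. in $\{u>0\}$ and $\Delta v\le\chi_{A^c}$ a.e., then $(u-v)^+$ is subharmonic.*

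*Proof.* On the open set $\{u>v\}$ we have $u>0$, and so $\Delta(u-v)\ge0$. ∎

**Lemma 3.2.** *Let $v\ge0$.*

1. *If $0\le\Delta v\le1$ in $B_{2r}$ and $v(0)=0$, then $\sup_{B_r}v\le C_nr^2$.*
2. *If $v(x)>0$ and $\Delta v=1$ in $\{v>0\}\cap B_r(x)$, then $\sup_{B_r(x)}v\ge r^2/(2n)$.*

*Proof.* Part 1 is Harnack's inequality with a bounded right side. For part 2, the function $v(y)-|y-x|^2/(2n)$ is harmonic in $\{v>0\}\cap B_r(x)$ and positive at $x$. It is nonpositive where $v=0$, so it is positive somewhere on $\partial B_r(x)$. ∎

**Lemma 3.3.** *Let $v_j\ge0$ be locally uniformly bounded, and suppose $\Delta v_j=\chi_{\{v_j>0\}\setminus E_j}$ on balls exhausting $\mathbb R^n$. Assume $\chi_{E_j}\to\chi_E$ in $L^1_{loc}$. Then, along a subsequence, $v_j\to v$ in $C^1_{loc}$, where $\Delta v=\chi_{\{v>0\}\setminus E}$. Moreover, $\Delta v_j\to\Delta v$ in $L^1_{loc}$, and the sets $\{v_j>0\}\cup E_j$ converge to $\{v>0\}\cup E$ in $L^1_{loc}$.*

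*Proof.* The $W^{2,q}$ estimates give a limit $v$. On compact subsets of $\{v>0\}$ we eventually have $\Delta v_j=\chi_{E_j^c}$, while $\Delta v=0$ a.e. on $\{v=0\}$. This proves the equation. Finally, characteristic functions that converge weakly to a characteristic function converge in $L^1_{loc}$. ∎

**Proposition 3.4.** *Problem (1.2) has a unique solution, and it has the following properties.*

1. *$\Omega_0\subset\Omega_t$ and $\{x_n<h_-+t\}\subset\Omega_t\subset\{x_n<h_++t\}$.*
2. *$u_t\to0$ locally uniformly as $t\to0$. For $0<s<t$,*
$$\frac ts\,u_s\le u_t\le u_s+(t-s)(h_++t-x_n)^+.\tag{3.1}$$
3. *If $\Omega_0$ is an $L$-subgraph, then $u_t$ is monotone and $\Omega_t$ is an $L$-subgraph. Let $p_t$ be the positive harmonic function in $\Omega_t$ that vanishes on $\partial\Omega_t$ and has $p_t+x_n$ bounded, extended by zero. Then, for $s<t$,*
$$(t-s)p_s\le u_t-u_s\le(t-s)p_t.\tag{3.2}$$

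*Proof.* For the flat domain $\{x_n<c\}$ the solution is

$$w_c=\tfrac12\big[((c+t-x_n)^+)^2-((c-x_n)^+)^2\big].$$

Minimize $\int_{B_R}(\frac12|\nabla u|^2+\chi_{\Omega_0^c}u)$ over $u\ge0$ with boundary values $w_{h_+}$. The minimizer solves the equation in $B_R$. By Lemma 3.1 it lies between $w_{h_-}$ and $w_{h_+}$. Lemma 3.3 gives a solution as $R\to\infty$.

Lemma 3.1 also gives uniqueness, monotonicity with respect to $\Omega_0$, and the first inequality in (3.1). In the connected set $\Omega_0$, the function $u_t$ is nonnegative, harmonic and not identically zero, so it is positive. Since $\Delta(u_t-u_s)=\chi_{\Omega_t\setminus\Omega_s}\ge0$, the maximum principle in $\{x_n<h_++t\}$ gives the second inequality in (3.1).

If $\Omega_0$ is an $L$-subgraph and $\xi\in\Gamma$, then $u_t(\cdot+\xi)$ is the solution for the larger domain $\Omega_0-\xi$. Hence $u_t$ is monotone. Finally, $u_t-u_s$ is nonnegative, harmonic in $\Omega_s$, subharmonic in $\Omega_t$, and zero on $\partial\Omega_t$. The maximum principle in these two domains gives (3.2). ∎

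### 3.2 The Weiss energy

For an open cone $K$, a *$K$-solution* is a function $v\ge0$ on $\mathbb R^n$ with $\Delta v=\chi_{\{v>0\}\setminus K}$. For $K$-solutions, "homogeneous" always means of degree two. Define

$$W(r,v)=\int_{B_1}\big(|\nabla v^{(r)}|^2+2\chi_{K^c}v^{(r)}\big)-2\int_S(v^{(r)})^2.$$

Suppose $v$ is a $K$-solution with $v(0)=0$. By Lemmas 3.2 and 3.3, the functions $v^{(r)}$ have subsequential limits as $r\to0$ and as $r\to\infty$. We call these *blow-ups* and *blow-downs*.

**Lemma 3.5.** *Let $v$ be a $K$-solution with $v(0)=0$.*

1. *$W(r,v)$ is nondecreasing in $r$, and it is constant if and only if $v$ is homogeneous.*
2. *Blow-ups and blow-downs are homogeneous $K$-solutions, with energies $W(0^+,v)$ and $W(\infty,v)$ respectively.*
3. *A homogeneous $K$-solution $U$ has energy $\int_{B_1\setminus K}U$.*
4. *If some blow-down of $v$ vanishes, then $v\equiv0$.*

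*Proof.* The function $h=r\partial_rv^{(r)}=x\cdot\nabla v^{(r)}-2v^{(r)}$ vanishes where $v^{(r)}=0$. Integration by parts therefore gives

$$r\partial_rW=2\int_Sh^2+2\int_{B_1}(\chi_{K^c}-\Delta v^{(r)})h=2\int_Sh^2.$$

This proves part 1. Part 2 follows because $W(\rho,v^{(r)})=W(\rho r,v)$. Part 3 is Green's formula. In part 4 we have $0\le W(0^+,v)\le W(\infty,v)=0$. Thus $v$ is homogeneous and equals its blow-down. ∎

## 4. Rigidity up to the waiting time

This section proves Theorem 2.2. From now on $x_0=0$. The upper bound for $T$ follows from Proposition 3.4(1), and $u_T(0)=0$ by continuity in time.

### 4.1 Stability of the zero limit

**Lemma 4.1.** *Let $0$ be an acute point. There is $\kappa>0$ such that, whenever $2r\le r_0$ and $\sup_{B_{2r}}u_t\le\kappa r^2$, we have $u_t(0)=0$.*

*Proof.* Let $\varphi>0$ be the first eigenfunction of $\Sigma$, extended by zero. Choose $\epsilon>0$ with $\varphi>2\epsilon$ on $F$. Put $G(s)=s^2/(4\epsilon)$ for $0\le s\le2\epsilon$ and $G(s)=s-\epsilon$ for $s\ge2\epsilon$. Then

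$$V(x)=c|x|^2G(\varphi(x/|x|))$$

is $C^{1,1}$, and $\Delta V\le1$ if $c>0$ is small. Where $\varphi>2\epsilon$,

$$\Delta V=c\big[(2n-\mu_1(\Sigma))\varphi-2n\epsilon\big]<0.$$

Hence $\Delta V\le\chi_{\Omega_0^c}$ in $B_{r_0}$.

Let $|x|=r$. If $\varphi(x/r)\ge2\epsilon$, then $V(x)\ge c\epsilon r^2\ge u_t(x)$, provided $\kappa\le c\epsilon$. Otherwise a ball $B_{c_1r}(x)$ misses $\Omega_0$, where $c_1\in(0,1)$ is independent of $x$ and $r$. Lemma 3.2(2) then gives $u_t(x)=0$, provided $\kappa<c_1^2/(2n)$.

Thus $u_t\le V$ on $\partial B_r$. By Lemma 3.1 the same holds in $B_r$, and so $u_t(0)=0$. ∎

Since $u_t\to0$ as $t\to0$, the lemma gives $T>0$. It also gives

$$\tfrac\kappa4r^2\le\sup_{B_r}u_T\le C_nr^2\qquad(0<r\le r_0).\tag{4.1}$$

Indeed, if the lower bound failed for one $r$, the lemma would apply at times slightly larger than $T$. The upper bound is Lemma 3.2(1).

Every limit $v$ of $u_T^{(r)}$ as $r\to0$ is therefore a $K$-solution with $v(0)=0$ that does not vanish identically on $B_1$. Such a function cannot be harmonic in $B_1$, by the strong maximum principle. Lemma 3.3 now proves Theorem 2.2(2).

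### 4.2 Nothing happens before time $T$

Fix $0<t<T$ and put $b=T/t>1$. Let $v$ and $\tilde v$ be limits of $u_t^{(r)}$ and $u_T^{(r)}$ along a common sequence $r\to0$. By (3.1), $\tilde v\ge bv$. Blowing down along a common sequence gives homogeneous $K$-solutions with $\tilde U\ge bU$.

Both functions have degree two, so the boundary terms in Green's formula cancel. Since $\{U>0\}\subset\{\tilde U>0\}$,

$$0=\int_{B_1}(\tilde U\Delta U-U\Delta\tilde U)=\int_{(B_1\cap\{U>0\})\setminus K}(\tilde U-U)\ge(b-1)\int_{B_1\setminus K}U.$$

Thus $U$ is harmonic. It is nonnegative and vanishes at the origin, so $U\equiv0$. Lemma 3.5(4) gives $v\equiv0$. Hence

$$\sup_{B_r}u_t=o(r^2)\qquad(t<T).$$

By Lemma 3.3, the tangent cone of $\Omega_t$ is $K$. If $x\in\Omega_t\cap B_r$, Lemma 3.2(2) gives $\operatorname{dist}(x,\Omega_0)^2\le2n\sup_{B_{2r}}u_t=o(r^2)$. This proves Theorem 2.2(1).

### 4.3 The angle at time $T$ in the plane

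Let $K=\{re^{i\psi}:\psi\in I\}$, where $I=(-\theta/2,\theta/2)$ and $0\le\theta<\pi/2$.

**Lemma 4.2.** *Homogeneous $K$-solutions have only finitely many energies. If $U$ is a nonzero one, the total angle of $\{U>0\}\cup K$ belongs to $\{\pi-\theta,\pi+\theta,2\pi-\theta\}$.*

*Proof.* Write $U=r^2\phi(\psi)$, so that

$$\phi''+4\phi=\chi_{\{\phi>0\}\setminus I}.$$

At every zero of $\phi$ we have $\phi'=0$. On a component of $\{\phi>0\}$ that is a proper arc disjoint from $I$, it follows that $\phi=\frac12\sin^2(\psi-\psi_0)$. Such a component has length $\pi$ and makes a fixed contribution to the energy.

If $\theta=0$, there are one or two such components, or else $\phi>0$ everywhere and $\int\phi=\pi/2$. The claims follow in this case.

Let $\theta>0$. Since $U$ is harmonic in $K$, either $\phi\equiv0$ on $I$ or $\phi>0$ on $I$. In the first case there is room for exactly one component, and the total angle is $\pi+\theta$.

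In the second case, let $J\supset I$ be the component containing $I$, with length $\beta$ and midpoint $\psi_1$. Multiplying the equation by $e^{2i\psi}$ and integrating over $J$ gives

$$e^{2i\psi_1}\sin\beta=\sin\theta.$$

The value $\beta=\theta$ is impossible, since $\phi$ would then solve the homogeneous equation with zero Cauchy data. Hence $\beta\in\{\pi-\theta,\pi+\theta,2\pi-\theta\}$ and $e^{2i\psi_1}=\pm1$. This leaves finitely many arcs $J$, and each determines $\phi|_J$ through its Cauchy data. A further component fits only if $\beta=\pi-\theta$, and then the total angle is $2\pi-\theta$. ∎

The function $W(r)=W(r,u_T)$ need not be monotone, because $\Omega_0$ is not a cone. We claim that it nevertheless converges as $r\to0$.

It is bounded and continuous. If it does not converge, choose $\liminf W<b<b'<\limsup W$, where $b$ is not the energy of a homogeneous solution. There are radii $r_j'<r_j\to0$ with

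$$W(r_j')=b',\qquad W(r_j)=b,\qquad W\ge b\ \text{ on }[r_j',r_j].$$

Let $v$ be a limit of $u_T^{(r_j)}$. By Lemma 3.5, $W(\rho,v)\le W(1,v)=b$ for $\rho\le1$. This forces $r_j'/r_j\to0$, and hence $W(\rho,v)=b$ for all $\rho\le1$. A blow-up of $v$ then has energy $b$, a contradiction.

Consequently every limit of $u_T^{(r)}$ has constant energy and is homogeneous. It is nonzero by (4.1). By Lemmas 3.3 and 4.2, the limit points of $2r^{-2}|\Omega_T\cap B_r|$ lie in $\{\pi-\theta,\pi+\theta,2\pi-\theta\}$. These limit points form a connected set, so there is only one. This completes the proof of Theorem 2.2. ∎

## 5. The conjugate cone

In this section $K=K(a)$ is an $L$-subgraph and $0<a<a_d$. A nonzero monotone $K$-solution is positive on $K$. Indeed, its positivity set is invariant under $\Gamma\subset K$, so it meets $K$, and the solution is harmonic there.

**Proposition 5.1.** *There is at most one nonzero monotone homogeneous $K$-solution $U$, and its positivity set is $K^*=K(a^*)$.*

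*Proof.* The set $\Omega=\{U>0\}$ is a cone and an $L$-subgraph, and it contains $K$.

**Step 1: $U$ is independent of $z$.** Fix $\xi\in\Gamma$. The function $g=\partial_\xi U\ge0$ is homogeneous of degree one and vanishes outside $\Omega$. In $\Omega$ it satisfies

$$-\Delta g=\partial_\xi\chi_K\ge0.$$

This measure is not zero. Otherwise $\chi_K$ would be constant in $\Omega$ along lines parallel to $\xi$. Every such line enters $K$, so we would have $\Omega=K$ a.e., and $U$ would be harmonic and hence zero.

Both $g$ and the positive first eigenfunction $\varphi_1$ of $\Omega\cap S$ belong to $H_0^1(\Omega\cap S)$. Testing the equation with $\varphi_1$ gives

$$(\mu_1(\Omega\cap S)-(n-1))\int g\varphi_1>0.$$

Thus $\mu_1(\Omega\cap S)>n-1$. Each $\partial_{z_i}U$ is harmonic in $\Omega$, is homogeneous of degree one, and vanishes on $\partial\Omega$. It must therefore vanish identically.

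We now work in $\mathbb R^d$, replacing $\Gamma$ by its projection, which is an open convex cone contained in $K$. The set $\Omega$ is still connected, and its boundary has measure zero.

**Step 2: reflections.** For a unit vector $\xi$ with $\xi\cdot\nu>0$, let $\sigma_\xi$ be the reflection in $\xi^\perp$. Put

$$H_\xi=\{y\cdot\xi>0\},\qquad w_\xi=U\circ\sigma_\xi-U.$$

We claim that $w_\xi\le0$ in $H_\xi$. The set of $\xi$ for which this holds is relatively closed in the open hemisphere. By monotonicity it contains the unit vectors of $\Gamma$. It remains to show that it is open.

In $H_\xi$ we have $\chi_K\circ\sigma_\xi\le\chi_K$, so $w_\xi^+$ is subharmonic there by Lemma 3.1. Let $E_\xi=\{w_\xi>0\}\cap H_\xi\cap S$. Homogeneity gives

$$\int_{E_\xi}|\nabla_Sw_\xi|^2\le2d\int_{E_\xi}w_\xi^2.$$

By the Sobolev inequality, $E_\xi$ is either empty or has measure at least $c(d)>0$.

Suppose the claim holds at $\xi_0$, and write $\sigma,H,w$ for the corresponding objects. The set $O=H\cap\sigma\Omega$ is contained in $\Omega$. In $O$ we have $w\le0$ and $\Delta w=\chi_K-\chi_K\circ\sigma\ge0$. On each component of $O$, therefore, either $w<0$ or $w\equiv0$.

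Assume that $w\equiv0$ on a component $O'$, and consider the relatively closed subset

$$\Omega'=\Omega\cap\overline{O'\cup\sigma O'}$$

of $\Omega$. It is also open. A point of $\Omega\cap\overline{O'}$ in $H$ has $U\circ\sigma=U>0$, so it lies in $O'$; the reflected case is the same. A point of $\Omega'$ on the mirror is the center of a ball in $\Omega$ whose half in $H$ meets $O'$, and so lies in $O'$.

Hence $\Omega'=\Omega$ and $U\circ\sigma=U$. The equation then gives $\sigma K=K$, which is false because $\xi_0\cdot\nu>0$.

Thus $w<0$ throughout $O$. Almost every point of $S$ lies in $O$, in $\{y\cdot\xi_0<0\}$, or outside $\sigma\overline\Omega$. In each case it is outside $E_\xi$ for $\xi$ close to $\xi_0$. Dominated convergence gives $|E_\xi|\to0$ as $\xi\to\xi_0$, so $E_\xi$ is empty for nearby $\xi$. This proves the claim.

**Step 3: the aperture.** Let $y,\tilde y\in S$ satisfy $y\cdot\nu>\tilde y\cdot\nu$. Step 2 with $\xi=(y-\tilde y)/|y-\tilde y|$ gives $U(y)\ge U(\tilde y)$. By continuity, $U|_S$ is a nondecreasing function of $y\cdot\nu$. Hence $\Omega=K(b)$ for some $b\in[a,\pi)$.

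Both $U$ and the harmonic polynomial $Y$ have degree two, so $\int_{B_1}Y\Delta U=0$. Since

$$\int_0^b(d\cos^2\psi-1)\sin^{d-2}\psi\,d\psi=\cos b\,\sin^{d-1}b,$$

we obtain $\cos b\,\sin^{d-1}b=\cos a\,\sin^{d-1}a$. Thus $b=a$ or $b=a^*$. If $b=a$, then $U$ is harmonic and hence zero. Therefore $b=a^*$.

Two such solutions differ by an entire harmonic function that vanishes outside $K^*$, so they coincide. ∎

**Corollary 5.2.** *A monotone $K$-solution $v$ with $v(0)=0$ and with a nonzero blow-up equals $U$.*

*Proof.* The blow-up is $U$ by Proposition 5.1. By Lemma 3.5(4), every blow-down is nonzero, so it is also $U$. Hence $W(\cdot,v)$ is constant and $v=U$. ∎

*Proof of Theorem 2.3.* Write $K=\{x_n<k(x')\}$ and $K_\epsilon=\{x_n<k(x')+\epsilon|x'|\}$. Since $\lambda(K)>2$, Proposition 7.1(4) gives $\lambda(K_{2\epsilon})>2$ for small $\epsilon$. Near the origin, $\Omega_0\subset K_\epsilon$. Choosing a smooth domain $\Sigma$ with $\overline{K_\epsilon}\cap S\subset\Sigma\subset K_{2\epsilon}$ shows that the origin is acute. Theorem 2.2 now gives $0<T<\infty$ and part 1.

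Every limit $v$ of $u_T^{(r)}$ is monotone. By (4.1), $\sup_{B_\rho}v\ge\kappa\rho^2/4$ for all $\rho>0$. Corollary 5.2 shows that $U$ exists and that

$$u_T^{(r)}\to U\quad\text{in }C^1_{loc}\text{ as }r\to0.\tag{5.1}$$

Lemma 3.3 gives part 2.

For $t>T$, the point $(0,f_t(0))$ lies outside $\overline{\Omega_0}$. Near it, $u_t$ solves the classical obstacle problem, and Proposition 7.3 gives part 3. ∎

## 6. Self-similarity

We keep the hypotheses of Theorem 2.3. Constants may now depend on the solution, but not on $t$ near $T$.

Since $K(a_d)\subsetneq K^*\subsetneq K(\pi/2)$, we have $1<\lambda<2$. Let $P$ be the positive harmonic function of degree $\lambda$ in $K^*$ that vanishes on $\partial K^*$, normalized by $P(\nu)=1$ and extended by zero.

### 6.1 The pressure near time $T$

For small $r$, put $m(r)=p_T(r\nu)$. The domains $\Omega_T/r$ converge to $K^*$. By Proposition 7.1(1), the functions $p_T(r\,\cdot)/p_T(A_r)$ are precompact. Their limits are positive and harmonic in $K^*$ and vanish outside it, so they are multiples of $P$ by Proposition 7.1(2). Hence

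$$p_T(r\,\cdot)/m(r)\to P\quad\text{locally uniformly as }r\to0.\tag{6.1}$$

In particular, $m(r)$ is comparable to $p_T(A_r)$. Iterating (6.1) over dyadic scales gives, for every $\delta>0$,

$$C_\delta^{-1}(\rho/r)^{\lambda-\delta}\le\frac{m(\rho)}{m(r)}\le C_\delta(\rho/r)^{\lambda+\delta}\qquad(0<r\le\rho\le r_\delta).\tag{6.2}$$

For $t\ne T$ close to $T$, write $\varepsilon=|t-T|$. Define $\ell=\ell(t)$ as the smallest positive solution of

$$\ell^2=\varepsilon\,m(\ell).\tag{6.3}$$

By (6.2), $m(r)=r^{\lambda+o(1)}$. Thus $\ell$ exists, tends to zero, and satisfies $\ell=\varepsilon^{1/(2-\lambda)+o(1)}$.

Set $\eta=(2-\lambda)/2$. Using (6.2) at small scales and $p_T(A_\rho)\le C\rho$ at scales bounded below, we obtain

$$\frac{\varepsilon\,p_T(A_\rho)}{\rho^2}\le C\Big(\frac\ell\rho\Big)^\eta\qquad\text{for all }\rho\ge\ell.\tag{6.4}$$

The next estimate shows that the solution is linear in time, to leading order, on all scales much larger than $\ell$.

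**Proposition 6.1.** *There are $\eta_1,R_0,C>0$ such that, for $t$ close to $T$ and $r\ge R_0\ell$,*

$$\sup_{B_r}|u_t-u_T-(t-T)p_T|\le C\varepsilon\Big(\frac\ell r\Big)^{\eta_1}p_T(A_r).$$

*Proof.* Let $u,p,D$ denote the solution, pressure and domain at the earlier of the times $t$ and $T$. Let $u',p',D'$ denote those at the later time. Then $0\in\partial D$ and $p\le p_T\le p'$. By (3.2), the expression to be estimated is at most $\varepsilon(p'-p)$.

Take $x\in B_\rho\cap D'\setminus D$, and put $s=\min(\operatorname{dist}(x,\partial D'),\rho)$. The cone $x-\Gamma$ misses $D$. Hence $B_s(x)$ contains a ball of radius $cs$ on which $u=0$, $u'>0$ and $\Delta u'=1$. By Lemma 3.2(2), (3.2) and Proposition 7.1(1),

$$s^2\le C\sup_{B_{2\rho}}(u'-u)\le C\varepsilon\,p'(A_\rho).$$

The boundary Hölder estimate in the same proposition now gives

$$\sup_{B_\rho\setminus D}p'\le C\Big(\frac{\varepsilon\,p'(A_\rho)}{\rho^2}\Big)^{\alpha/2}p'(A_\rho).\tag{6.5}$$

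Define

$$N(r)=\sup_{\rho\ge r}\frac{p'(A_\rho)}{p(A_\rho)}.$$

This function is continuous and tends to $1$ as $r\to\infty$. With $\eta_1=\alpha\eta/2$, estimates (6.4) and (6.5) yield

$$\sup_{B_\rho\setminus D}p'\le C(\ell/\rho)^{\eta_1}N(r)^{1+\alpha/2}p(A_\rho)\qquad(\rho\ge r\ge\ell).$$

The function $p'-p$ is bounded and harmonic in $D$, with boundary values $p'$. Applying Corollary 7.2 and summing a geometric series gives

$$\sup_{B_r}(p'-p)\le C(\ell/r)^{\eta_1}N(r)^{1+\alpha/2}p(A_r)\qquad(r\ge\ell).\tag{6.6}$$

Evaluate this estimate at $A_r$, and do the same at all larger radii. The result is

$$N(r)-1\le C(\ell/r)^{\eta_1}N(r)^{1+\alpha/2}.$$

If $R_0$ is large, this excludes $N(r)=2$ for $r\ge R_0\ell$. By continuity, $N<2$ throughout that range. Now (6.6) proves the proposition. ∎

### 6.2 Uniqueness of the profiles

For $\tau\in\mathbb R$, call a $K$-solution $v$ a *$\tau$-profile* if, for some $\delta>0$,

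$$\sup_{B_R}|v-U-\tau P|=O(R^{\lambda-\delta})\qquad\text{as }R\to\infty.\tag{6.7}$$

This notion depends only on $K$, since $U$ and $P$ do.

**Lemma 6.2.** *If $v$ is a $\tau$-profile, $\tilde v$ is a $\tilde\tau$-profile and $\tau\le\tilde\tau$, then $v\le\tilde v$. In particular, there is at most one $\tau$-profile.*

*Proof.* By Lemma 3.1, $w=(v-\tilde v)^+$ is subharmonic. By (6.7), $w=O(|x|^{\lambda-\delta})$ at infinity for some $\delta>0$.

Write $K^*=\{x_n<k^*(x')\}$ and $K^*_\epsilon=\{x_n<k^*(x')+\epsilon|x'|\}$. A point $x\notin K^*_\epsilon$ is at distance at least $c_\epsilon|x|$ from $K^*$. Outside $K^*$ we have $U=P=0$, so $v=o(|x|^2)$ there. Lemma 3.2(2) shows that $v(x)=0$ if $x\notin K^*_\epsilon$ and $|x|$ is large. Hence $w$ vanishes outside $K^*_\epsilon+C_\epsilon e_n$ for some constant $C_\epsilon$.

Choose $\epsilon$ so that $\lambda'=\lambda(K^*_{2\epsilon})>\lambda-\delta$. The positive homogeneous harmonic function $Q$ of $K^*_{2\epsilon}$ satisfies $Q\ge c|x|^{\lambda'}$ on $K^*_\epsilon$. For any $b>0$, the maximum principle in large truncated cones gives $w\le bQ(\cdot-C_\epsilon e_n)$ in $K^*_\epsilon+C_\epsilon e_n$. Let $b\to0$. ∎

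*Proof of Theorem 2.4(1).* Let $t\to T^\pm$. By (6.3), Proposition 6.1 becomes

$$\sup_{B_R}\Big|u_t^{(\ell)}-u_T^{(\ell)}\mp\frac{p_T(\ell\,\cdot)}{m(\ell)}\Big|\le CR^{-\eta_1}\frac{p_T(\ell A_R)}{m(\ell)}\qquad(R\ge R_0).$$

By (5.1), (6.1) and Lemma 3.3, the functions $u_t^{(\ell)}$ are precompact, and every limit is a $(\pm1)$-profile. Lemma 6.2 shows that the whole family converges to the unique such profile $v_\pm$.

This function is nonzero and monotone, so $D_\pm=\{v_\pm>0\}$ contains $K$. Lemma 3.3 gives $\Omega_t/\ell\to D_\pm$. The only blow-down of $v_\pm$ is $U$, so $D_\pm/R\to K^*$ as $R\to\infty$.

We have $v_-(0)=0$ and $v_-\ne U$. By Corollary 5.2, all blow-ups of $v_-$ vanish. Thus the tangent cone of $D_-$ at the origin is $K$.

For $t>T$, inequality (3.2) gives $v_+\ge U+P$ in the limit. Since $\lambda<2$, Lemma 3.2(1) forces $v_+(0)>0$. By uniqueness, $v_+$ is independent of $z$. Hence $D_+$ contains both $K^*$ and the set $\{y=0\}$, and so it contains $\overline K$. Proposition 7.3 shows that $\partial D_+$ is analytic. ∎

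### 6.3 The exact rate

We now prove Theorem 2.4(2). By (6.3), it suffices to show that $m(r)/r^\lambda$ has a finite positive limit.

**Step 1: a rate in (5.1).** Let $\lambda=\lambda_1<\lambda_2\le\cdots$ be the degrees associated with the Dirichlet eigenvalues of $K^*\cap S$. This domain lies strictly inside a hemisphere, whose second eigenvalue is $2n$. Therefore $\lambda_2>2$. Fix

$$0<\beta<\min(\sigma/n,\lambda_2-2).$$

Put $w=u_T-U$ and $M(r)=\sup_{B_r}|w|$. We claim that

$$M(r)\le Cr^{2+\beta}\qquad(0<r\le1).\tag{6.8}$$

Let $E=\chi_{\Omega_0}-\chi_K$. By hypothesis, $\|E(r\,\cdot)\|_{L^n(B_R)}\le C_Rr^{\sigma/n}$ for small $r$. We have $\Delta w=\chi_{\Omega_T}-\chi_{K^*}-E$, and $(\chi_{\Omega_T}-\chi_{K^*})w\ge0$. Hence $\Delta|w|\ge-|E|$.

Suppose (6.8) fails. Then

$$\Lambda_j=\max_{0<r\le1}\frac{M(r)}{r^2\max(r,1/j)^\beta}\longrightarrow\infty.$$

The maximum is attained because $M(r)=o(r^2)$. Let $r_j$ be a maximizing radius. Then $r_j\to0$ and $M(r_j)\ge\Lambda_jr_j^{2+\beta}$. The functions $w_j=w(r_j\,\cdot)/M(r_j)$ satisfy

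$$\sup_{B_1}|w_j|=1,\qquad\sup_{B_\rho}|w_j|\le\max(\rho^2,\rho^{2+\beta})\quad(0<\rho\le1/r_j).$$

Also $\Delta|w_j|\ge-|g_j|$, where $g_j=r_j^2E(r_j\,\cdot)/M(r_j)$ tends to zero in $L^n_{loc}$.

On compact subsets of $K^*$ we eventually have $\Delta w_j=-g_j$. Moreover, $w_j$ vanishes outside the $L$-subgraph $(\Omega_T/r_j)\cup K^*$, which converges to $K^*$. Interior estimates and Proposition 7.1(3) give a subsequence converging locally uniformly in $\mathbb R^n$. Its limit $h$ is harmonic in $K^*$, vanishes outside $K^*$, and satisfies

$$\sup_{B_1}|h|=1,\qquad|h(x)|\le\max(|x|^2,|x|^{2+\beta}).$$

Expand $h$ in the Dirichlet eigenfunctions of $K^*\cap S$. The $i$-th coefficient is a combination of $r^{\lambda_i}$ and $r^{2-n-\lambda_i}$. None of these exponents lies in $[2,2+\beta]$, so the bounds at zero and at infinity force every coefficient to vanish. This contradiction proves (6.8).

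**Step 2: a rate for the interface.** Since $f_0\le f_T$ and $k\le k^*$, the hypothesis gives

$$\max(f_0,k)\le\min(f_T,k^*)+C|x'|^{1+\sigma}$$

near the origin. Let $|x'|\le r$ and $s=|f_T(x')-k^*(x')|$. If $s$ exceeds a large multiple of $r^{1+\sigma}$, there is a ball of radius $cs$ between the graphs of $f_T$ and $k^*$ that misses $\Omega_0\cup K$. On this ball one of $u_T,U$ vanishes, while the other is positive with Laplacian $1$. Lemma 3.2(2) gives $s^2\le CM(Cr)$. In either case,

$$|f_T-k^*|\le Cr^{1+\beta/2}\qquad\text{on }\{|x'|\le r\}.\tag{6.9}$$

**Step 3: the pressure.** Fix a small $r$, and let $\delta=Cr^{1+\beta/2}$ be the bound in (6.9). Let $g$ be the bounded harmonic function in $(K^*-\delta e_n)\cap B_r$ that equals $p_T$ on the spherical boundary and zero on the lateral boundary. By (6.9) and Proposition 7.1(1),

$$0\le p_T-g\le Cr^{\alpha\beta/2}m(r).$$

Take $\rho=r^{1+b}$ with $b=\alpha\beta/8$, and let $s\in[1/2,1]$. By (6.2), $m(s\rho)\ge cr^{2b}m(r)$. Therefore

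$$g(s\rho\nu)=m(s\rho)\big(1+O(r^{2b})\big).$$

Apply Proposition 7.1(2) at the vertex $-\delta e_n$ to $g$ and $P(\cdot+\delta e_n)$. Since $\delta/\rho=O(r^{\beta/2-b})$, we obtain

$$\frac{m(s\rho)}{m(\rho)}=s^\lambda\big(1+O(\rho^{b'})\big)$$

for some $b'>0$, uniformly in $s\in[1/2,1]$. These errors are summable over dyadic scales. Thus $m(\rho)/\rho^\lambda$ converges to a finite positive limit. ∎

### 6.4 The planar profiles

We finally prove Theorem 2.4(3). Here $\lambda=1/(1-\gamma)$. Write $v=v_\pm$, $D=D_\pm$ and $\tau=\pm1$.

By uniqueness, $D$ is symmetric about the real axis. Let $Z$ map $\{\operatorname{Re}\zeta>0\}$ conformally onto $D$, real on the positive axis, with $Z(\infty)=\infty$. For $D_-$ we have $Z(0)=0$. For $D_+$ we normalize $Z(1)=0$.

The boundary of $D_-$ cannot touch $\partial K\setminus\{0\}$. At such a point Hopf's lemma in $K$ would give $\nabla v\ne0$, whereas $\nabla v=0$ wherever $v=0$. By Proposition 7.3, $\partial D$ is therefore analytic, except at the origin in the minus case.

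**Step 1: a boundary identity.** Consider

$$h=2v-x\cdot\nabla v=-\partial_\rho v^{(\rho)}\big|_{\rho=1}.$$

On compact subsets of $D$ we have $\Delta v^{(\rho)}=\chi_{K^c}$ for $\rho$ near $1$. Thus $h$ is harmonic in $D$, and it vanishes continuously on $\partial D$. Since $v^{(\rho)}$ is a $\tau\rho^{\lambda-2}$-profile, Lemma 6.2 gives $\tau h\ge0$.

The error in (6.7) is harmonic in $K$, so it can be differentiated along the positive axis. There we obtain $h(x)\sim(2-\lambda)\tau x^\lambda$. Hence $\tau h\circ Z$ is a positive multiple of $\operatorname{Re}\zeta$, and

$$Z(\zeta)\sim c\,\zeta^{1-\gamma}\qquad\text{as }\zeta\to+\infty,\tag{6.10}$$

with $c>0$.

On the analytic boundary, $D^2v=\mathbf n\otimes\mathbf n$, where $\mathbf n$ is the unit normal. Hence $|\nabla h|=|x\cdot\mathbf n|$ there. In conformal coordinates, this says that $|\operatorname{Re}(Z\overline{Z'})|$ is constant on the imaginary axis. By continuity and symmetry,

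$$Z(\zeta)Z'(-\zeta)+Z(-\zeta)Z'(\zeta)$$

is locally constant on that axis. Differentiating shows that $q=Z''/Z$ satisfies $q(\zeta)=q(-\zeta)$ there.

Thus $q$ extends to an even function. In the minus case it is holomorphic on $\mathbb C\setminus\{0\}$. In the plus case it is meromorphic on $\mathbb C$, with at most simple poles at $\pm1$.

**Step 2: the differential equation.** Koebe's estimates give

$$|Z''|\le\frac{C|Z'|}{\operatorname{Re}\zeta}\le\frac{C\operatorname{dist}(Z,\partial D)}{(\operatorname{Re}\zeta)^2}.$$

Hence $|q|\le C|\operatorname{Re}\zeta|^{-2}$. This holds everywhere in the minus case, and for $|\zeta|\ge2$ in the plus case.

For real $s$, the function $q(\zeta)((\zeta-is)^2+s^2/4)^2$ is bounded by $Cs^2$ on the circle $|\zeta-is|=|s|/2$. Here $s\ne0$ in the minus case, and $|s|\ge4$ in the plus case. The maximum principle gives $|q|\le Cs^{-2}$ on $|\zeta-is|\le|s|/4$. Consequently $|q|\le C|\zeta|^{-2}$, for all $\zeta\ne0$ in the minus case and for large $\zeta$ in the plus case.

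Liouville's theorem now yields

$$\zeta^2Z''=c_0Z\quad\text{for }D_-,\qquad(\zeta^2-1)Z''=c_0Z\quad\text{for }D_+.$$

In both equations infinity is a regular singular point, with exponents $s$ satisfying $s(s-1)=c_0$. By (6.10), $c_0=-\gamma(1-\gamma)$.

In the minus case, $Z=b\zeta^{1-\gamma}+b'\zeta^\gamma$ with $b>0$. Positivity near zero gives $b'\ge0$, and $D_-\ne K^*$ gives $b'\ne0$. Rescaling $\zeta$ and $Z$ produces $Z_-$.

In the plus case, differentiation shows that $Z'$ solves Legendre's equation of degree $-\gamma$. It is regular and positive at $1$, so it is a positive multiple of $\mathsf P_{-\gamma}$. This gives $Z_+$ and completes the proof of Theorem 2.4. ∎

## 7. Appendix

The constants in the first proposition depend only on $n$ and $L$, and $0<\alpha\le1$. A *Martin function* of an $L$-subgraph is a positive harmonic function that vanishes continuously on the boundary, extended by zero.

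**Proposition 7.1.** *Let $D$ be an $L$-subgraph with $0\in\overline D$.*

1. *A Martin function $p$ satisfies $C^{-1}p(A_r)\le p(A_{2r})\le Cp(A_r)$, and*
$$p(x)\le C\min\Big(1,\frac{\operatorname{dist}(x,D^c)}r\Big)^\alpha p(A_r)\qquad(x\in B_r).$$
2. *Suppose $0\in\partial D$. There is $\Lambda\ge2$ with the following property. If $g,h$ are positive and harmonic in $D\cap B_{\Lambda r}$ and vanish continuously on $\partial D\cap B_{\Lambda r}$, then*
$$\Big|\log\frac{g(x)h(y)}{g(y)h(x)}\Big|\le C(\rho/r)^\alpha\qquad(x,y\in D\cap\overline{B_\rho},\ \rho\le r).$$
*In particular, the Martin function is unique up to a factor.*
3. *If $0\le w\le1$ is continuous in $B_{2r}$, vanishes outside $D$, and satisfies $\Delta w\ge-|g|$, then*
$$w(x)\le C\Big(\frac{\operatorname{dist}(x,D^c)}r\Big)^\alpha+Cr\|g\|_{L^n(B_{2r})}\qquad(x\in B_r).$$
4. *If $D=\{x_n<k(x')\}$ is a cone, then $\lambda(\{x_n<k(x')+\epsilon|x'|\})\to\lambda(D)$ as $\epsilon\to0$.*

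*Proof.* Parts 1 and 2 are the Harnack, Carleson, boundary Hölder and boundary Harnack estimates; see [JK] and [CS, Chapter 11]. When the origin is far from the boundary relative to $r$, part 1 is the interior Harnack inequality.

For part 3, subtract the Green potential of $|g|$ in $B_{2r}$. Then apply the boundary Hölder estimate to the positive part, which is subharmonic and vanishes outside $D$.

For part 4, the normalized homogeneous Martin functions are precompact by part 1. Every limit is a homogeneous Martin function of $D$. ∎

**Corollary 7.2.** *Let $D$ be an $L$-subgraph with $0\in\partial D$ and Martin function $p$. If $q\ge0$ is bounded, continuous on $\overline D$ and harmonic in $D$, then*

$$\sup_{D\cap B_r}q\le C\sum_{j\ge0}\frac{p(A_r)}{p(A_{2^jr})}\sup_{\partial D\cap B_{2^jr}}q.$$

*Proof.* Write $q=\sum_jq_j$, where $q_0$ has the boundary values of $q$ in $B_r$, and $q_j$ has those in $B_{2^jr}\setminus B_{2^{j-1}r}$. When $2^{j-1}\le\Lambda$, use the maximum principle and the comparability of $p(A_r)$ and $p(A_{2^jr})$. For larger $j$, the function $q_j$ vanishes on $\partial D\cap B_{2^{j-1}r}$. Compare it with $p$ by Proposition 7.1(2), and then use Proposition 7.1(1). ∎

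**Proposition 7.3** ([Ca], [KN]). *Suppose $v\ge0$ solves $\Delta v=\chi_{\{v>0\}}$ near a point of $\partial\{v>0\}$ at which $\{v=0\}$ has positive density. Then the free boundary is an analytic hypersurface near that point, and $v$ is analytic up to it from the positive side. In particular, if $\{v>0\}$ is a Lipschitz subgraph, its graph function is analytic there.*

## References

[AK] T. Alazard and H. Koch, *The Hele-Shaw semi-flow*, arXiv:2312.13678.

[APW] S. Agrawal, N. Patel and S. Wu, *Rigidity of acute angled corners for one phase Muskat interfaces*, Adv. Math. 412 (2023).

[BN] H. Berestycki and L. Nirenberg, *On the method of moving planes and the sliding method*, Bol. Soc. Brasil. Mat. 22 (1991).

[Ca] L. Caffarelli, *The regularity of free boundaries in higher dimensions*, Acta Math. 139 (1977).

[CJK] S. Choi, D. Jerison and I. Kim, *Regularity for the one-phase Hele-Shaw problem from a Lipschitz initial surface*, Amer. J. Math. 129 (2007).

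[CK] S. Choi and I. Kim, *Waiting time phenomena of the Hele-Shaw and the Stefan problem*, Indiana Univ. Math. J. 55 (2006).

[CKM] C. Collins, I. Kim and S. Munoz, *Space-time geometry of Hele-Shaw flow*, arXiv:2608.16509.

[CS] L. Caffarelli and S. Salsa, *A Geometric Approach to Free Boundary Problems*, Grad. Stud. Math. 68, AMS, 2005.

[DGN] H. Dong, F. Gancedo and H. Q. Nguyen, *Global well-posedness for the one-phase Muskat problem*, Comm. Pure Appl. Math. 76 (2023).

[EJ] C. M. Elliott and V. Janovský, *A variational inequality approach to Hele-Shaw flow with a moving boundary*, Proc. Roy. Soc. Edinburgh Sect. A 88 (1981).

[Gu] B. Gustafsson, *Applications of variational inequalities to a moving boundary problem for Hele Shaw flows*, SIAM J. Math. Anal. 16 (1985).

[JK] D. Jerison and C. Kenig, *Boundary behavior of harmonic functions in non-tangentially accessible domains*, Adv. Math. 46 (1982).

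[KLV] J. R. King, A. A. Lacey and J. L. Vázquez, *Persistence of corners in free boundaries in Hele-Shaw flow*, European J. Appl. Math. 6 (1995).

[KN] D. Kinderlehrer and L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977).

[Li] Z. Liang, *Global well-posedness for the Hele-Shaw problem with point injection*, arXiv:2605.11251.

[Sa] M. Sakai, *Small modifications of quadrature domains*, Mem. Amer. Math. Soc. 206 (2010), no. 969.

[Si] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).

[STT] R. Schwab, S. Tu and O. Turanova, *Well-posedness for viscosity solutions of the one-phase Muskat problem in all dimensions*, preprint, 2024.

[We] G. S. Weiss, *A homogeneity improvement approach to the obstacle problem*, Invent. Math. 138 (1999).
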